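# Unconditional uniqueness and analyticity up to the contact line for the thin-film equation near self-similarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seis constructed global solutions of $\partial_tu+\operatorname{div}(u\nabla\Delta u)=0$ in $\mathbb R^N$ for Lipschitz-small perturbations of the self-similar droplet. He proved uniqueness within a small ball of an adapted function space, and analyticity in time and in the angular variables. We remove both restrictions, in every dimension. His solution is the only energy-dissipating zero-contact-angle weak solution with its initial datum, and it is analytic in all variables up to the contact line. We also prove weak–strong uniqueness for classical droplets of arbitrary size and shape.

## 1. Introduction

### 1.1 Known results

We consider

$$\partial_tu+\operatorname{div}(u\nabla\Delta u)=0\quad\text{in }\mathbb R^N,\ N\ge1. \tag{1}$$

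Let $\mathbb B$ be the closed unit ball, and put

$$\rho(z)=\tfrac12(1-|z|^2),\qquad \lambda=(1+2(N+2)(N+4)t)^{\frac1{N+4}},\qquad \tau=\frac{\log\lambda}{2(N+2)}.$$

A function $w(\tau,z)$ with small Lipschitz norm defines a droplet $U$ by

$$U\big(t,\lambda(1+w)z\big)=\lambda^{-N}\rho(z)^2(1+w)^4\quad(z\in\mathbb B),\qquad U=0\text{ elsewhere}. \tag{2}$$

The choice $w=0$ gives the self-similar Smyth–Hill solution.

**Theorem S** (Seis [S, Theorems 1 and 2, and Step 3 of their proof]). *There is $\varepsilon_0>0$ such that for $\|g\|_{W^{1,\infty}}\le\varepsilon_0$ there exists $w\in C([0,\infty)\times\mathbb B)\cap C^\infty((0,\infty)\times\mathbb B)$ with $w(0)=g$ and the following properties.*

* **(S1)** *$U$ solves (1) in $\{U>0\}$, and $\sup_\tau\|w(\tau)\|_{W^{1,\infty}}\le C\|g\|_{W^{1,\infty}}$.*
* **(S2)** *Let $y$ denote $\tau>0$ together with the angles of $z$. Then $|\partial_y^\alpha w|\le C^{|\alpha|+1}\alpha!$, locally uniformly in $y$ and uniformly in $|z|\le1$.*

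*It is the only solution that is small in $L^\infty W^{1,\infty}\cap X(p)$, where $X(p)$ is a weighted space controlling four derivatives.*

Uniqueness is conditional in the same way in the related perturbative theories [GKO, G, J, SW, GI]. It does not exclude a weak solution with the same datum that, for example, sheds droplets or develops a precursor film.

The best results I know beyond such classes are one-dimensional.

* Majdoub, Masmoudi and Tayachi [MMT] prove uniqueness when the datum is a Dirac mass.
* Taranets and Chugunova [TC] prove uniqueness, for all power mobilities, when *both* solutions consist near their contact points of monotone ramps on which $uu_{xx}/u_x^2$ lies in prescribed bands. They record as open the question of Beretta, Bertsch and Dal Passo [BBD] whether the zero contact angle alone selects a unique solution.

Relative-energy proofs of weak–strong uniqueness exist for Korteweg and Cahn–Hilliard systems [GLT, HHL]. To my knowledge they do not cover a moving contact line, across which $\Delta U$ jumps. I also know of no proof that Seis's solutions are analytic in the normal direction at the contact line.

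### 1.2 Notions of solution

For $f\in H^1$ and a compactly supported vector field $\zeta\in W^{2,\infty}$, put $E(f)=\frac12\int|\nabla f|^2$ and

$$B(f;\zeta)=\int\Big(\nabla\zeta:\nabla f\otimes\nabla f+\tfrac12|\nabla f|^2\operatorname{div}\zeta+f\,\nabla f\cdot\nabla\operatorname{div}\zeta\Big).$$

This equals $-\int\Delta f\operatorname{div}(f\zeta)$ if $f\in H^2$, and $\int f\zeta\cdot\nabla\Delta f$ if $f\in H^3$.

Let $u\ge0$ be bounded in $L^1\cap H^1$ and weakly continuous in $H^1$ on $[0,T]$, with $u(0)=u_0$. Suppose that $\partial_tu+\operatorname{div}(uV)=0$ in distributions, where $\iint u|V|^2<\infty$. We call $u$ a **weak solution** if

$$\int uV\cdot\zeta=B(u;\zeta)\quad\text{for a.e. }t\text{ and all }\zeta\in C_c^\infty, \tag{3}$$

$$E(u(t))+\int_0^t\!\!\int u|V|^2\le E(u_0)\quad\text{for all }t. \tag{4}$$

Identity (3) encodes $V=\nabla\Delta u$ and the zero contact angle. If $V=\nabla\Delta u$ on $\{u>0\}$, it follows from either of the usual conditions.

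* *$u(t)\in H^2$ is continuous and locally $H^3$ on its positivity set.* Test $\nabla\Delta u$ with $(u-\epsilon)_+\zeta$, integrate by parts, and let $\epsilon\to0$.
* *$N=1$, and $u(t)\in C^1(\mathbb R)$ is smooth on its positivity set* (the condition of [BBD]). On a component of that set, $S=(u^2/2)_{xx}-\frac32u_x^2$ has derivative $uu_{xxx}\in L^1$. Hence $S$ has a limit at each finite endpoint $a$, and this limit equals $\lim u^2/(x-a)^2=0$. Integrating by parts on each component gives (3).

We prove uniqueness in a larger class. We call $u$ a **dissipative solution** if, instead of (3) and (4), there is $0\le G\in L^2(0,T)$ such that

$$e(t):=E(u_0)-\frac12\int_0^t\Big(G^2+\int u|V|^2\Big),\qquad D(t):=e(t)-E(u(t))\ge0$$

for all $t$, and, with $\Lambda=N+2$,

$$B(u;\zeta)\le G\Big(\int u|\zeta|^2\Big)^{1/2}+\Lambda\|\nabla\zeta\|_\infty D\quad\text{for a.e. }t\text{ and all }\zeta\in C_c^\infty. \tag{5}$$

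Weak solutions are dissipative, with $G^2=\int u|V|^2$. This definition combines De Giorgi's formulation of gradient flows [AGS], used for weak–strong uniqueness in [HL], with an energy defect as in, for example, [HHL].

A **classical solution** on a compact interval $I$ is a function $U=(\tilde v_+)^2$ that solves (1) in $\Omega=\{U>0\}$. Here $\tilde v\in C^\infty(I\times\mathbb R^N)$, the set $\{\tilde v\ge0\}$ is compact, and $\nabla\tilde v\ne0$ on $\{\tilde v=0\}$. Seis's solution is classical on compact subintervals of $(0,\infty)$, but in general not at $t=0$.

### 1.3 New results

**Theorem 1 (unconditional uniqueness).** *There is $\varepsilon_1=\varepsilon_1(N)>0$ such that the following holds if $\|g\|_{W^{1,\infty}}\le\varepsilon_1$. The function $U$ of Theorem S is a weak solution, and every dissipative solution with datum $U(0)$ equals $U$. In particular, $U$ is the only weak solution with this datum.*

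The competitor is not assumed to be small, continuous or compactly supported.

**Theorem 2 (weak–strong stability).** *Let $U$ be any classical solution on $[0,T]$, and let $u$ be any dissipative solution. Put*

$$\mathcal R(t)=\int|\nabla(u-U)(t)|^2+\int_{\{U(t)=0\}}u(t).$$

*Then $\mathcal R(t)\le C\mathcal R(0)$ on $[0,T]$, with $C=C(U,T,\|u_0\|_{L^1})$. In particular, $u_0=U(0)$ implies $u=U$.*

**Theorem 3 (full analyticity).** *The function $w$ of Theorem S is real analytic on $(0,\infty)\times\mathbb B$, including the boundary. Hence, for $t>0$, $\sqrt U|_{\{U>0\}}$ extends analytically in $(t,x)$ across the contact line.*

**Corollary 4.** *For the data of Theorem 1, the Wasserstein minimizing movement scheme for $E$ (see [MMS]) converges to $U(t)$ in $H^1$ for every $t$, without passing to a subsequence.*

For these data and linear mobility, Theorems 1 and 2 answer the question of [BBD] affirmatively among solutions satisfying the energy inequality. We do not claim uniqueness for arbitrary $H^1$ data.

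Section 2 derives a relative energy inequality in which the contact-line terms cancel. For Lipschitz data its Gronwall coefficient is not integrable at $t=0$. Sections 3 and 4 bound this coefficient by a small multiple of $1/t$, and show that the relative energy vanishes at $t=0$ at a fixed algebraic rate.

## 2. The relative energy

Let $u$ be dissipative. By mollification and cutoff, (5) holds for compactly supported $\zeta\in W^{2,\infty}$, and the continuity equation can be tested with any bounded Lipschitz function $\psi(t,x)$. In particular, mass is conserved. Two applications of Young's inequality give, for a.e. $t$ and all such $\zeta$,

$$\frac d{dt}\Big(e+\int u\psi\Big)\le\int u\Big(\psi_t+\tfrac12|\nabla\psi|^2+\tfrac12|\zeta|^2\Big)-B(u;\zeta)+\Lambda\|\nabla\zeta\|_\infty D. \tag{6}$$

The exceptional set of times does not depend on $\zeta$, so $\zeta$ may be chosen separately at each time.

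Let $U$ be classical. Write $v=\sqrt U$, $h=u-U$, $\Omega_t=\{U(t)>0\}$, and $\xi=\nabla\Delta U$ on $\overline\Omega$. Dividing (1) by $2v$ gives $v_t+\xi\cdot\nabla v+\frac12v\operatorname{div}\xi=0$. Thus $\partial\Omega_t$ moves with velocity $\xi$. Since $U\in C^{1,1}$,

$$B(U;\zeta)=\int U\xi\cdot\zeta,\qquad \frac d{dt}E(U)=-\int U|\xi|^2. \tag{7}$$

Let $b(\cdot,\cdot\,;\zeta)$ be the symmetric bilinear form of $B(\cdot\,;\zeta)$. Then

$$-B(u;\zeta)=-B(h;\zeta)-2b(u,U;\zeta)+B(U;\zeta). \tag{8}$$

Polarization in $H^2$ and density give, for $f\in H^1$,

$$2b(f,U;\zeta)=-\int\Delta U\operatorname{div}(f\zeta)+\int\nabla f\cdot\nabla\operatorname{div}(U\zeta). \tag{9}$$

**Lemma 5.** *Let $U$ be classical on $I\subset[0,T]$. Let $q$ be a bounded Lipschitz function on $I\times\mathbb R^N$ with $q=\Delta U$ in $\Omega$. Then*

$$H=D+\frac12\int|\nabla h|^2+\int_{\Omega_t^c}qu$$

*is absolutely continuous on $I$, and the following holds for a.e. $t$. If $\bar\xi\in W^{2,\infty}$ is a compactly supported extension of $\xi(t)$, if $0\le\theta\le1$ is smooth, and if $\zeta=(1-\theta)\bar\xi$, then*

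$$\begin{aligned}H'\le{}&-B(h;\zeta)+2b(h,U;\theta\bar\xi)+\int\theta U|\xi|^2\\&+\int_{\Omega_t^c}u\Big(q_t+\tfrac12|\nabla q|^2+\tfrac12|\bar\xi|^2\Big)+\Lambda\|\nabla\zeta\|_\infty D.\end{aligned} \tag{10}$$

*Proof.* Since $-\int\nabla u\cdot\nabla U=\int_{\Omega_t}qu$, we have $H=e+E(U)+\int uq$. This is absolutely continuous.

For $f\in C_c^\infty(\mathbb R^N)$, the identity $\operatorname{div}(U\bar\xi)=-U_t$ and Reynolds' transport theorem give

$$\int\nabla f\cdot\nabla\operatorname{div}(U\bar\xi)=\frac d{dt}\int U\Delta f=\frac d{dt}\int_{\Omega_t}fq=\int_{\Omega_t}\big(fq_t+\operatorname{div}(fq\xi)\big).$$

Inserting this in (9) yields

$$2b(f,U;\bar\xi)=\int_{\Omega_t}f\,(q_t+|\xi|^2),$$

with no boundary term. By density this holds for $f=u$. By (7) and (8),

$$-B(u;\zeta)=-B(h;\zeta)-\int_{\Omega_t}u(q_t+|\xi|^2)+2b(h,U;\theta\bar\xi)+\int(1+\theta)U|\xi|^2.$$

Insert this in (6) with $\psi=q$, and add the energy identity (7). On $\Omega_t$ we have $\frac12|\nabla q|^2+\frac12|\zeta|^2\le|\xi|^2$, so (10) follows. ∎

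*Proof of Theorem 2.* On the contact line, $\Delta U=2|\nabla\tilde v|^2>0$. We may therefore choose $q$ with $q\ge c>0$ outside $\Omega$, and then $H\simeq D+\mathcal R$.

Take $\theta=0$. Take extensions $\bar\xi$ that are uniformly bounded in $W^{2,\infty}$ and supported in a ball $\{|x|<R\}$, where $\Omega_t\subset\{|x|<R/2\}$ for all $t$. Poincaré's inequality and mass conservation give

$$\int_{|x|<R}h^2\le C\int|\nabla h|^2+C\Big(\int_{\Omega_t^c}u\Big)^2\le CH.$$

Hence (10) gives

$$H'\le CH\quad\text{on any compact interval on which }U\text{ is classical}. \tag{11}$$

Since $D(0)=0$, Gronwall's lemma finishes the proof. ∎

## 3. Short-time bounds for Seis's solution

From now on, $U$ is given by Theorem S. In Sections 3 and 4, implicit constants depend only on $N$.

Let $\delta>0$ be small, to be fixed in Section 4.3. Put $T_0=\delta^4$, $\eta=\delta^{1/2}$ and $\varepsilon_1=c\delta$ with $c$ small. With $\hat x=x/\lambda$ and $\hat v=\lambda^{N/2}v$, formula (2) gives

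$$2\hat v+|\hat x|^2=(1+w)^2,\qquad \nabla_{\hat x}\hat v+\hat x=\frac{(1+w)\nabla w}{1+w+z\cdot\nabla w}. \tag{12}$$

Hence, for $0\le t\le T_0$,

$$|v-\rho|+|\nabla v+x|\le\delta\ \text{ in }\Omega_t,\qquad \Omega_t=\{s\omega:|\omega|=1,\ 0\le s<R_t(\omega)\}, \tag{13}$$

where $\|R_t-1\|_{W^{1,\infty}}\le\delta$. In particular, $v(t)$ is $2$-Lipschitz on $\mathbb R^N$, and $v(t,s\omega)\gtrsim R_t(\omega)-s$.

**Lemma 6.** *$U(t)\to U(0)$ in $H^1$ as $t\to0$, and $U$ is a weak solution with $V=\xi$.*

*Proof.* The energy is bounded near $t=0$, so (7) gives $\int_0^{T_0}\!\int U|\xi|^2<\infty$.

Let $\chi\in C_c^\infty(\Omega_0)$. For small times, $U$ is bounded below near $\operatorname{supp}\chi$. Elliptic regularity then gives $\chi U\in L^2_tH^3$, and the equation gives $\partial_t(\chi U)\in L^2_tH^{-1}$. So $\chi U$ is continuous in $H^1$ up to $t=0$.

Moreover, $|\nabla U|\le4v$ is uniformly small outside a large compact subset of $\Omega_0$ for small times, and it has bounded support. This proves the convergence. Now (3) and (4) follow from (7). ∎

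**Lemma 7.** *There is $c_0\in(0,1)$ with the following property. If $t,t'\in[0,T_0]$, $a>0$, $v(t,x)\le a$ and $|t'-t|\le c_0a^2$, then $|v(t',x)-v(t,x)|\le a/2$.*

*Proof.* Let $\varphi$ be a mollifier of radius $l=a/14$ centred at $x$, and put $m=(l^2+\int U\varphi)^{1/2}$. Then $|m-v(\cdot,x)|\le3l$, and $v\lesssim m$ on $\operatorname{supp}\varphi$. Therefore

$$|(m^2)'|=|B(U;\nabla\varphi)|\lesssim m^3l^{-3}.$$

Thus $|m'|\lesssim1/a$ as long as $m\le2a$. For small $c_0$ this gives $|m(t')-m(t)|\le l$, and the claim follows. ∎

### 3.1 A local estimate at the contact line

Write $y=(y',s)$ with $s=y_N\ge0$. Suppose that a solution is given locally by $v(t,y',s+\phi(t,y))=s$. In these coordinates the spatial gradient is $\tilde\nabla=\nabla-\frac{\nabla\phi}{1+\phi_s}\partial_s$. With $\mathbf n=\tilde\nabla s$, equation (1) becomes

$$\phi_t=(1+\phi_s)\,(2\mathbf n\cdot\tilde\nabla+s\tilde\nabla\cdot\tilde\nabla)\,(|\mathbf n|^2+s\tilde\nabla\cdot\mathbf n). \tag{14}$$

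Put $K_R=(-R,R)^{N-1}\times(0,R)$ and $Q_R=(-R/4,0)\times K_R$. The coordinates are those of [J], and the weighted norms below follow [GKO].

**Lemma 8.** *Let $\phi\in C^\infty(\overline{Q_2})$ solve (14). If $\nu=\sup_{Q_2}|\nabla\phi|$ is small enough, then $|\nabla^k\phi(0,\cdot)|\lesssim\nu$ on $\overline{K_1}$ for $1\le k\le6$.*

*Proof.* Let $\|\cdot\|_\sigma$ denote the norm of $L^2(s^\sigma dy)$. Put $L_\sigma=-s\Delta-(\sigma+1)\partial_s$ and $L=L_1$. The operator $L$ is symmetric in $L^2(s\,dy)$.

*Step 1: elliptic estimates.* Let $\psi\in C_c^\infty(\{s\ge0\})$ and $\sigma\ge0$. Integration by parts gives

$$-\int s^\sigma\psi_sL_\sigma\psi=\frac{\sigma+1}2\|\nabla\psi\|_\sigma^2,\qquad \|\nabla^2\psi\|_{\sigma+2}^2-\|\Delta\psi\|_{\sigma+2}^2\le C_\sigma\|\nabla\psi\|_\sigma\|\nabla^2\psi\|_{\sigma+2}.$$

Hence $\|\nabla^2\psi\|_{\sigma+2}\le C_\sigma\|L_\sigma\psi\|_\sigma$. We also use Hardy's inequality $\|\psi\|_\sigma\le C_\sigma\|\psi_s\|_{\sigma+2}$.

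We claim that, for even $n$,

$$\|\nabla^{n+2}\psi\|_{n+3}\le C_n\|\nabla^nL\psi\|_{n+1}.$$

The case $n=0$ was just proved. Apply the case $n-2$ to a tangential derivative $\partial'\psi$ and use Hardy's inequality. This gives $\|\nabla^n\partial'\psi\|_{n+1}\le C_n\|\nabla^nL\psi\|_{n+1}$. For $|\alpha|=n$,

$$L_{n+1}\partial^\alpha\psi=\partial^\alpha L\psi+\alpha_N\Delta'\partial^{\alpha-e_N}\psi-(n-\alpha_N)\partial_s\partial^\alpha\psi.$$

Each of the last two terms either vanishes or has order $n+1$ and contains a tangential derivative. The estimate for $L_{n+1}$ therefore proves the claim. Iterating it gives

$$\|\nabla^{2k}\psi\|_{2k+1}\le C_k\|L^k\psi\|_1. \tag{15}$$

*Step 2: products.* Put $W=\nabla\phi$. A term of *type* $(j,n)$ is an expression

$$c(W)\,s^j\prod_{i=1}^p\partial^{\alpha_i}W,\qquad c\text{ smooth},\quad p\ge1,\quad|\alpha_i|\ge1,\quad\sum|\alpha_i|=n.$$

Call it *nonlinear* if $p\ge2$ or $c(0)=0$. The right side of (14) is a sum of terms of types $(j,j+1)$ with $0\le j\le2$, and its linear part is $-L^2\phi$. So $\phi_t+L^2\phi=f$, where $f$ is a sum of nonlinear terms of these types.

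We may assume $\nu>0$. Fix an integer $m>6+N/2$, and for $1\le R\le2$ put

$$Z(R)=1+\nu^{-1}\|s^{m+2}\nabla^{2m+3}W\|_{L^2(Q_R,\,s\,dy\,dt)}.$$

For $\gamma\ge1$ and $1\le k\le n'$ we have

$$\int_{K_R}s^\gamma|\nabla^kW|^{2n'/k}\lesssim\nu^{2n'/k-2}\Big(\nu^2+\int_{K_R}s^\gamma|\nabla^{n'}W|^2\Big). \tag{16}$$

Indeed, apply the usual Gagliardo–Nirenberg inequality on $K_R\cap\{s>\sigma\}$, multiply by $\sigma^{\gamma-1}$, and integrate over $0<\sigma<1/2$.

On $K_R$, Hardy's inequality reads $\|F\|_\sigma\lesssim\|F_s\|_{\sigma+2}+\|F\|_{\sigma+2}$. Iterating it and using (16), we obtain on $K_R$

$$\|\nabla^{j+m+1}W\|_{2j+1}\lesssim\|\nabla^{2m+3}W\|_{2m+5}+\nu\qquad(0\le j\le m+2).$$

Now use Hölder's inequality and (16) with $n'=j+m+1$ and $\gamma=2j+1$. Every term $\mathcal T$ of type $(j,n)$ with $j\le m+2$ and $n\le j+m+1$ then satisfies

$$\|\mathcal T\|_{L^2(Q_R,\,s\,dy\,dt)}\lesssim\nu Z(R)^{n/(j+m+1)}, \tag{17}$$

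with an additional factor $\nu$ if $\mathcal T$ is nonlinear. If $n\le j+m$, the exponent is at most $\vartheta=1-1/(2m+3)$.

*Step 3: localization.* Let $1\le R<R'\le2$. Let $\chi$ be a standard cutoff that equals $1$ on $Q_R$ and vanishes near the initial and lateral faces of $Q_{R'}$, other than $\{s=0\}$. Let $\bar\phi(t)$ be the $s\,dy$-mean of $\phi$ over $K_1$. Then $\psi=\chi(\phi-\bar\phi)$ satisfies

$$\psi_t+L^2\psi=F:=\chi f+\chi_t(\phi-\bar\phi)-\chi\bar\phi'+[L^2,\chi](\phi-\bar\phi).$$

Apply $L^m$ and test with $sL^{m+2}\psi$ to get

$$\sup_t\|L^{m+1}\psi\|_1^2+\int\|L^{m+2}\psi\|_1^2\,dt\lesssim\int\|L^mF\|_1^2\,dt. \tag{18}$$

The operator $L^m$ is a linear combination of operators $s^i\partial^\alpha$ with $0\le i\le m$ and $|\alpha|=m+i$. Thus $L^mf$ consists of nonlinear terms of types $(j,j+m+1)$ with $j\le m+2$.

Apart from $\chi L^mf$, every term of $L^mF$ is a function bounded by $C(R'-R)^{-C}$ times one of the following:

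* $\phi-\bar\phi$ or $W$, both of which are $O(\nu)$;
* a term of type $(j,n)$ with $j\le m+2$ and $n\le j+m$;
* $\bar\phi'$, whose $L^2$ norm is $\lesssim\nu Z(R')^\vartheta$ by (14) and (17).

Therefore (15), (17), (18) and Young's inequality give, for small $\nu$,

$$Z(R)\le C\nu Z(R')+C(R'-R)^{-C}Z(R')^\vartheta\le\tfrac12Z(R')+C'(R'-R)^{-C'}.$$

Since $Z(2)<\infty$, the standard iteration lemma gives $Z(3/2)\lesssim1$.

Finally, use (18) and (15) with $(R,R')=(1,3/2)$. This gives $\|\nabla^{2m+2}\psi(0)\|_{2m+3}\lesssim\nu$. Hardy's inequality and the bounded support yield $\|\psi(0)\|_{H^m}\lesssim\nu$, and Sobolev's embedding concludes the proof. ∎

### 3.2 Pointwise bounds

Put

$$r=v+\sqrt t,\qquad \ell=t^{1/4}r^{1/2},\qquad\text{so that}\quad\sqrt t\le\ell\le r.$$

**Proposition 9.** *For $0<t\le T_0$ and $2\le k\le6$, we have $|\nabla^kv|\lesssim\eta\,\ell^{1-k}$ in $\Omega_t$.*

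*Proof.* Fix $(t,x)$ and put $a=v(t,x)$.

*Case $a\le\sqrt t$.* Here $\ell\simeq\sqrt t$. Rotate so that $x=-|x|e_N$. Let $t'\in[t/2,t]$ and $|x'|\lesssim\sqrt t$. By (13), the function $v(t',x',\cdot)$ on $(-\infty,-\frac12]$ vanishes up to some point and then increases, with slope at least $\frac14$, to a value above $\frac14$.

Let $X(t',x',s)$ be its inverse, which is smooth up to $s=0$. For $s\le2\sqrt t$, (13) gives $X=-1+O(\delta)$ and hence $\nabla v=e_N+O(\delta)$. By scale invariance,

$$\phi(t'',y)=t^{-1/2}X(t+tt'',\sqrt t\,y)-y_N$$

solves (14) on $Q_2$, and $|\nabla\phi|\lesssim\delta$. Lemma 8 and the chain rule give $|\nabla^kv(t,x)|\lesssim\delta\,t^{(1-k)/2}$.

*Case $a>\sqrt t$.* Put $l=\kappa t^{1/4}a^{1/2}\simeq\ell$ with a small fixed $\kappa$, and put $\mu=l/a\le\kappa$. The function

$$\tilde U(t',y)=a^{-2}U(t+\kappa^4tt',x+ly)$$

solves (1) on $[-1,0]\times\{|y|\le1\}$. By Lemma 7, $\frac1{16}\le\tilde U\le4$ and $|\nabla\tilde U|\lesssim\mu$ there.

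For a mollifier $\varphi$ of radius $d\le\frac12$, we have $|\frac d{dt'}\int\tilde U\varphi|=|B(\tilde U;\nabla\varphi)|\lesssim\mu d^{-3}$. So on $\{|y|\le\frac12\}$, the function $\tilde U$ is $\frac14$-Hölder in time with constant $\lesssim\mu$. Consequently $f=(\tilde U-1)/\mu$ is uniformly bounded there, and it solves

$$f_{t'}+\tilde U\Delta^2f+\nabla\tilde U\cdot\nabla\Delta f=0.$$

This equation is uniformly parabolic, with Hölder leading coefficient and bounded lower-order coefficient. Interior $L^p$ estimates [So] bound $\nabla f$, and hence $\nabla\tilde U$, in a Hölder norm. Interior Schauder estimates [So], applied successively to the differentiated equations, then bound each spatial derivative of $f(0,\cdot)$ on $\{|y|\le\frac14\}$.

It follows that $y\mapsto(\nabla v)(t,x+ly)+x$ is bounded in $C^{10}$ on this ball. By (13), it has size $O(\delta+l)=O(\delta)$. By interpolation, its derivatives of orders $1$ to $5$ are $O(\delta^{1/2})$, which is the claim. ∎

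For $U=v^2$ we obtain, on $\overline{\Omega_t}$,

$$U\le r^2,\quad|\nabla U|\lesssim r,\quad|\nabla^2U|\lesssim r/\ell,\quad|\nabla^kU|\lesssim\eta r\ell^{1-k}\ \ (3\le k\le6). \tag{19}$$

In particular,

$$|\xi|\lesssim\eta t^{-1/2},\qquad|\nabla\xi|\lesssim\eta t^{-3/4}r^{-1/2},\qquad|\nabla^2\xi|\lesssim\eta t^{-1}r^{-1}. \tag{20}$$

## 4. Proof of Theorem 1

Let $u$ be dissipative with $u_0=U(0)$. We first work on $0<t\le\min(T,T_0)$.

On $\partial\Omega_t$ we have $\Delta U=2|\nabla v|^2\in[1,3]$. By (19), we also have there

$$|\partial_t\Delta U|=|\Delta\operatorname{div}(U\xi)|\lesssim\eta/t,\qquad |\partial_tR_t|\lesssim|\xi|\lesssim\eta t^{-1/2}.$$

Extend $\Delta U|_\Omega$ by $q(t,s\omega)=\Delta U(t,R_t(\omega)\omega)$ for $s\ge R_t(\omega)$. We use this $q$ in the definition of $H$.

The domains $t^{-1/2}\Omega_t$ are uniformly Lipschitz. Stein's extension operator [St, Ch. VI, Theorem 5] is therefore bounded on $W^{2,\infty}$ of these domains, uniformly in $t$. By (20), this operator and a fixed cutoff give a compactly supported extension $\bar\xi$ with $|\nabla^k\bar\xi|\lesssim\eta t^{-(k+1)/2}$ for $k\le2$. Since $r=\sqrt t$ outside $\Omega_t$, we obtain

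$$|\nabla^k\bar\xi|\lesssim\frac\eta t\,r^{1-k}\quad\text{a.e. in }\mathbb R^N\quad(k=0,1,2), \tag{21}$$

$$1\le q\le3,\qquad|q_t|+|\nabla q|^2+|\bar\xi|^2\lesssim\frac\eta t\quad\text{a.e. in }\Omega_t^c. \tag{22}$$

### 4.1 The Gronwall inequality

The choice $\theta=0$ in (10) would require a bound for $\int h^2/r^2$, and $H$ does not provide one uniformly in $t$. It does control

$$\Phi=\frac{h^2}{r^2+|h|}.$$

**Lemma 10.** *For $h\in H^1\cap L^1$ we have $\int\Phi\lesssim\int|\nabla h|^2+\int_{\Omega_t^c}|h|$.*

*Proof.* By density and Fatou's lemma, we may assume $h\in C_c^\infty$. Outside $\Omega_t$, use $\Phi\le|h|$.

Fix a ray $\{s\omega\}$, and put $R=R_t(\omega)$ and $m=h(R\omega)$. For $s<R$ we have $r\gtrsim R-s$. Distinguishing the cases $|h|\le2|m|$ and $|h|>2|m|$ gives

$$\Phi\lesssim\frac{m^2}{(R-s)^2+|m|}+\frac{(h-m)^2}{(R-s)^2}.$$

Integrate over $(0,R)$ against $s^{N-1}ds$. By Hardy's inequality, the second term contributes at most $4\int_0^Rh_s^2s^{N-1}ds$. The first contributes $\lesssim|m|^{3/2}$, and

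$$|m|^{3/2}\le\frac32\int_R^\infty|h|^{1/2}|h_s|\,ds\lesssim\int_R^\infty(|h|+h_s^2)\,s^{N-1}ds.$$

Now integrate over $\omega$. ∎

**Lemma 11.** *There is $C_1=C_1(N)$ such that $H'\le C_1\eta H/t$ for a.e. $t\le T_0$.*

*Proof.* Fix $t$. The function $r$ is positive and $2$-Lipschitz. So there is a Whitney cover of $\mathbb R^N$ by balls $O_j$, with centres $x_j$, radii $r(x_j)/4$ and bounded overlap. It has a subordinate partition of unity $\varphi_j$ with $|\nabla^k\varphi_j|\lesssim r^{-k}$ for $k\le 2$. On $O_j$ we have $r\simeq r(x_j)$.

Call $O_j$ *good* if $\int_{O_j}|h|\le\int_{O_j}r^2$, and *bad* otherwise. By the Cauchy–Schwarz inequality,

$$\Big(\int_{O_j}|h|\Big)^2\le\int_{O_j}\Phi\cdot\int_{O_j}(r^2+|h|).$$

For a bad ball this gives

$$\int_{O_j}r^2\le\int_{O_j}|h|\le2\int_{O_j}\Phi. \tag{23}$$

For a good ball, together with Poincaré's inequality, it gives

$$\int_{O_j}\frac{h^2}{r^2}\lesssim\int_{O_j}|\nabla h|^2+\frac{(\int_{O_j}|h|)^2}{\int_{O_j}r^2}\lesssim\int_{O_j}(|\nabla h|^2+\Phi). \tag{24}$$

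Use (10) with $\theta=\sum_{\text{bad}}\varphi_j$. The fields $\zeta=(1-\theta)\bar\xi$ and $\theta\bar\xi$ both satisfy (21). They are supported in the union of the good balls and of the bad balls, respectively. By (19) and (20),

$$|B(h;\zeta)|\lesssim\frac\eta t\sum_{\text{good}}\int_{O_j}\Big(|\nabla h|^2+\frac{h^2}{r^2}\Big),$$

$$|b(h,U;\theta\bar\xi)|+\int\theta U|\xi|^2\lesssim\frac\eta t\sum_{\text{bad}}\int_{O_j}\big(r|\nabla h|+|h|+r^2\big).$$

By (23), (24) and Lemma 10, both right sides are $\lesssim\eta H/t$. By (21) and (22), so are the last two terms of (10). ∎

### 4.2 An initial rate

**Lemma 12.** *Let $\beta=1/(N+4)$. Then $H(t)\lesssim t^{\beta/2}$ for small $t$.*

*Proof.* We have $u(t)-u_0=-\operatorname{div}J$ with $\|J\|_{L^1}\le\int_0^t\!\int u|V|\lesssim\sqrt t$. Mollifying at scale $a$ and using the $H^1$ bound gives

$$\|u(t)-u_0\|_{L^2}\lesssim a+\sqrt t\,a^{-1-N/2}.$$

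The same holds for $U$, by Lemma 6. Take $a=t^\beta$. Since $u$ and $U$ have equal mass,

$$\|h(t)\|_{L^2}\lesssim t^\beta,\qquad\int_{\Omega_t^c}u=-\int_{\Omega_t}h\lesssim t^\beta. \tag{25}$$

Fix $\sigma\in(0,1)$. Choose a smooth $0\le\chi\le1$ with $|\nabla^k\chi|\lesssim\sigma^{-k}$ for $k\le3$, and with

$$\operatorname{supp}\chi\subset\{v(0)\ge\sigma\},\qquad\operatorname{supp}(1-\chi)\subset\{v(0)\le2\sigma\}.$$

For $t\le c_0\sigma^2$, Lemma 7 gives $v\ge\sigma/2$ on $\operatorname{supp}\chi$ and $v\le3\sigma$ on $\operatorname{supp}(1-\chi)$. For these times put

$$F=e+E(U)+\int u\,\Delta(\chi U)=D+\frac12\int|\nabla h|^2+\int\nabla u\cdot\nabla\big((1-\chi)U\big).$$

The last integral is $O(\sigma)$. Lemma 6, the weak continuity of $u$, and $e\le E(u_0)$ give

$$\limsup_{t\to0}F\le\int\nabla u_0\cdot\nabla\big((1-\chi)u_0\big)\lesssim\sigma.$$

Apply (6) with $\psi=\Delta(\chi U)$ and $\zeta=\chi\xi$. By (1) and (9),

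$$\int u\psi_t-2b(u,U;\chi\xi)=-\int u\chi|\xi|^2-\int\nabla u\cdot\nabla(U\xi\cdot\nabla\chi).$$

Using (7), (8) and $\chi^2\le\chi\le1$, we obtain

$$\begin{aligned}F'\le{}&-B(h;\chi\xi)-\int\nabla u\cdot\nabla(U\xi\cdot\nabla\chi)\\&+\frac12\int u\big(|\nabla\Delta(\chi U)|^2-|\chi\xi|^2\big)+\Lambda\|\nabla(\chi\xi)\|_\infty D.\end{aligned}$$

We have $r\gtrsim\sigma$ on $\operatorname{supp}\chi$, $r\simeq\sigma$ on $\operatorname{supp}\nabla\chi$, and $\sqrt t\le\sigma$. So (19) and (20) give

$$|\nabla(\chi\xi)|+|\nabla(U\xi\cdot\nabla\chi)|\lesssim\sigma^{-1}t^{-3/4},\qquad|\nabla^2(\chi\xi)|\lesssim\sigma^{-1}t^{-1},$$

$$|\chi\xi|\lesssim t^{-1/2},\qquad|\nabla\Delta(\chi U)-\chi\xi|\lesssim\sigma^{-1/2}t^{-1/4}\le t^{-1/2}.$$

The mass, the energies and $D$ are bounded. Hence, by (25),

$$F'\lesssim\sigma^{-1}\big(t^{-3/4}+t^{-1}\|h\|_{L^2}\big)\lesssim\sigma^{-1}t^{\beta-1}.$$

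Integration gives $D+\frac12\int|\nabla h|^2\lesssim\sigma+t^\beta/\sigma$ for $t\le c_0\sigma^2$. Given a small $t$, choose $\sigma=t^{\beta/2}$ and add (25). ∎

### 4.3 Conclusion

Fix $\delta$ so small that, in addition, $C_1\eta<\beta/2$. By Lemmas 11 and 12,

$$H(t)\le(t/s)^{C_1\eta}H(s)\longrightarrow0\quad\text{as }s\to0.$$

So $H=0$ up to time $\min(T,T_0)$. If $T>T_0$, apply (11) on $[T_0,T]$. Thus $u=U$ and $D=0$ on $[0,T]$. Together with Lemma 6, this proves Theorem 1. ∎

## 5. Proof of Corollary 4

The scheme with time step $\kappa$ starts from $u^0=U(0)$. It chooses $u^{k+1}$ to minimize $E+W_2^2(\cdot,u^k)/(2\kappa)$ among densities of the same mass. Let $\bar u_\kappa$ be the piecewise constant interpolant and $\tilde u_\kappa$ De Giorgi's variational interpolant. We use the following facts from [AGS, §§3.1–3.3 and Theorem 8.3.1].

* Every sequence $\kappa\to0$ has a subsequence along which both interpolants converge narrowly, at every time, to one continuous curve $u$.
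* For $t\in(k\kappa,(k+1)\kappa]$, both interpolants have energy at most $E(u^0)-\frac12\int_0^{k\kappa}(A_\kappa^2+G_\kappa^2)$. Here $A_\kappa$ is the discrete speed, and $G_\kappa(t)$ bounds the Wasserstein slope of $E$ at $\tilde u_\kappa(t)$.
* The limit solves a continuity equation with $\int_0^t\!\int u|V|^2\le\liminf\int_0^tA_\kappa^2$.

Put $G=\liminf G_\kappa$. By Fatou's lemma, the upper limit of the energies of either interpolant at time $t$ is at most $e(t)$. The convergence is therefore weak in $H^1$ and strong in $L^2_{\rm loc}$. Moreover $D\ge0$, and for either interpolant $u_\kappa$,

$$\limsup\int|\nabla(u_\kappa-u)(t)|^2\le2D(t). \tag{26}$$

The derivative of $E$ along the flow of $\zeta$ is $-B(\cdot\,;\zeta)$. Hence $B(\tilde u_\kappa;\zeta)\le G_\kappa(\int\tilde u_\kappa|\zeta|^2)^{1/2}$. By (26),

$$\limsup|B(\tilde u_\kappa;\zeta)-B(u;\zeta)|\le\Lambda\|\nabla\zeta\|_\infty D.$$

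This proves (5), so $u$ is dissipative. Section 4.3 gives $u=U$ and $D=0$, and then (26) gives strong convergence of the gradients. Equality of the masses gives convergence in $L^1$, and hence in $H^1$. The limit does not depend on the subsequence. ∎

## 6. Proof of Theorem 3

We use the following special case of a theorem of Gérard and Tahara [GT, Theorem 8.0.3].

**Theorem GT.** *Let $\Theta=s\partial_s$, and let $a_j$ and $\Psi_1$ be holomorphic near the origin. Suppose that $\mu^4-\sum_{j\le3}a_j(0)\mu^j$ has no positive integer root. Then*

$$\Theta^4Y=\sum_{j\le3}a_j(y)\Theta^jY+s\,\Psi_1\big(s,y,(\Theta^j\partial_y^\alpha Y)_{j+|\alpha|\le4,\ j\le3}\big)$$

*has a holomorphic solution near the origin with $Y(0,y)=0$.*

Fix a point with $\tau>0$ and $|z|=1$. Use $s=\rho(z)$ and $y\in\mathbb R^N$ (time and nondegenerate angles) as coordinates centred at this point.

*Step 1: all normal derivatives are holomorphic in $y$.* Expand $w(s,\cdot)$ in tensor Chebyshev polynomials on a small cube, with coefficients $w_k(s)$ for $0\le s\le s_0$. By (S2), $|w_k|\le Ce^{-c|k|}$. By smoothness, $\|w_k\|_{C^{2j}}\le C_j$. Interpolation gives

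$$\|w_k\|_{C^j}\le C_j'e^{-c|k|/2}.$$

The exponential rate does not depend on $j$. So $w$ is a $C^\infty$ function of $s\in[0,s_0]$ with values in the bounded holomorphic functions on one fixed polydisc about $y=0$.

*Step 2: the form of the equation.* Put $P=1+w+z\cdot\nabla w$. By (2),

$$\nabla_x=\frac1{\lambda(1+w)}\Big(\nabla-\frac{\nabla w}P\,z\cdot\nabla\Big),\qquad U=s^2\lambda^{-N}(1+w)^4.$$

Consider monomials $c\,s^i\prod_l\partial^{\gamma_l}w$ with $|\gamma_l|\ge2$, where $c$ is analytic in $s,y,w$ and the first derivatives of $w$. Give such a monomial the weight $i-\sum_l(|\gamma_l|-1)$.

The function $U$ has weight $2$, and each $x$-derivative lowers the weight by at most one. So $\operatorname{div}(U\nabla\Delta U)$ is a sum of monomials of nonnegative weight. The same is true of $U_t$, which involves only first derivatives of $w$.

The equation is affine in $\partial_s^4w$. Its top-order part is $2v^3\Delta^2v$. By (12), the coefficient of $\partial_s^4w$ is therefore

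$$2v^3\lambda^{-N/2}(1+w)^2P^{-1}|\nabla_xs|^4,$$

which is $s^3$ times a positive analytic function of $s,y,w,\nabla w$. Thus

$$s^3\partial_s^4w=\Psi\big(s,y,w,(J_{j\alpha})\big),\qquad J_{j\alpha}=s^{j+|\alpha|-1}\partial_s^j\partial_y^\alpha w, \tag{27}$$

where $1\le j+|\alpha|\le4$ and $j\le3$. The function $\Psi$ is holomorphic near the values that its arguments take at the origin. By Step 1 and the identity theorem, (27) also holds for small complex $y$ and small $s\ge0$.

*Step 3: a holomorphic solution.* Let $w_M$ be the Taylor polynomial of $w$ in $s$ of degree $M\ge2$. It is holomorphic, and it solves (27) up to an error divisible by $s^M$.

Insert $w_M+s^MY$ in (27). Writing $[\mu]_j=\mu(\mu-1)\cdots(\mu-j+1)$, we have

$$J_{j\alpha}[s^MY]=s^{M-1+|\alpha|}[\Theta+M]_j\,\partial_y^\alpha Y.$$

Division by $s^{M-1}$ gives

$$[\Theta+M]_4Y=\sum_{j=1}^3c_j(y)[\Theta+M]_jY+s\Psi_1,$$

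with $\Psi_1$ as in Theorem GT. Here $c_j=\partial\Psi/\partial J_{j0}$ is evaluated along $w$ at $s=0$, and so does not depend on $M$.

The characteristic roots are thus $\mu_i-M$ with fixed $\mu_i$. For large $M$, none is a positive integer. Theorem GT then gives a holomorphic solution $w^*=w_M+O(s^{M+1})$ of (27).

*Step 4: $w=w^*$.* We use the Ovsyannikov iteration. Put

$$Z=\big(s^{j+|\alpha|}\partial_s^j\partial_y^\alpha(w-w^*)\big)_{j+|\alpha|\le3}=O(s^{M+1}).$$

Subtract the two copies of (27) and multiply by $s$. Each expression $s^4\partial_s^j\partial_y^\alpha(w-w^*)$ with $j+|\alpha|=4$ and $\alpha\ne0$ equals $s\partial_{y_i}$ of a component of $Z$. Hence, for $0<s\le s_1$ and complex $|y_i|\le\varrho$,

$$s\partial_sZ=A_0Z+s\sum_{i=1}^NA_i\partial_{y_i}Z,\qquad|A_i|\le K\quad(0\le i\le N).$$

The numbers $s_1$ and $\varrho$ may depend on $M$. The constant $K$ does not, since it is determined by a local bound for the first derivatives of $\Psi$.

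Choose $M>K$, and put $n(s,\varrho')=s^{-K}\sup_{|y_i|\le\varrho'}|Z(s,y)|$. This function is bounded and tends to $0$ as $s\to0$. Integrating the system and using Cauchy's estimate, we get for $\varrho'<\varrho''\le\varrho$

$$n(s,\varrho')\le\frac{NK}{\varrho''-\varrho'}\int_0^sn(\sigma,\varrho'')\,d\sigma.$$

Iterate $k$ times with equal steps from $\varrho/2$ to $\varrho$:

$$n(s,\varrho/2)\le\frac{(2NKks/\varrho)^k}{k!}\,\sup n(\cdot,\varrho).$$

For $s<\varrho/(6NK)$, the right side tends to $0$ as $k\to\infty$. So $w=w^*$ near the origin in $\{s\ge0\}$, and $w$ is analytic at the chosen boundary point.

*Step 5: interior points.* In $|z|<1$, the function $w$ solves a locally uniformly parabolic quasilinear equation with analytic coefficients. Smooth solutions of such equations are analytic in space, locally uniformly in time [F]. By (S2), $w$ is also analytic in time, uniformly in space.

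On a small space-time cube, the Chebyshev coefficients of $w$ are therefore bounded both by $Ce^{-c|k_z|}$ and by $Ce^{-ck_\tau}$. They are then bounded by $Ce^{-c|k|/2}$, so $w$ is jointly analytic.

Finally, $(\tau,z)\mapsto(t,\lambda(1+w)z)$ is a local analytic diffeomorphism near each point of $(0,\infty)\times\mathbb B$. Since $\sqrt U=\lambda^{-N/2}\rho\,(1+w)^2$, the statement about $\sqrt U$ follows. ∎
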